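\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rn}{\mathbb{R}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\begin{document}

\title[Sharp exponents in high dimensions]{Sharp exponents for BMO and $A_p$ in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let BMO and $A_p$ be defined by Euclidean balls in $\rn$. We prove that the norms of the Riesz vector and of the centered maximal operator on $L^p(w)$ are at most $[w]_p^{\max(1,1/(p-1))}$ and $[w]_p^{1/(p-1)}$, respectively, times a fixed power of $\log(e[w]_p)$ and a constant depending only on $p$. Thus the optimal exponents of Petermichl and Buckley hold uniformly in the dimension. We also prove that the John--Nirenberg constant of BMO with the quadratic seminorm lies between $1-Cn^{-1/2}\log^{3/2}n$ and $1$. It therefore converges to its one-dimensional value as $n\to\infty$.
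\end{abstract}
\maketitle

\section{Preliminaries}

Let $\av\varphi B$ denote the mean of $\varphi$ over a Euclidean ball $B\subset\rn$, and put
$$
\Var_B\varphi=\av{\varphi^2}B-\av\varphi B^2,\qquad \|\varphi\|_*=\sup_B(\Var_B\varphi)^{1/2}.
$$
The John--Nirenberg constant $\ve_*(n)$ is the supremum of all $\ve$ such that
\begin{equation}\label{jn}
|\{x\in B:|\varphi(x)-\av\varphi B|>\lambda\}|\le C(n,\ve)\,|B|\,e^{-\ve\lambda/\|\varphi\|_*}
\end{equation}
for all $\varphi$, $B$ and $\lambda\ge0$. It is positive by \cite{jn}. If heat or Poisson averages replace ball averages throughout, we get constants $\ve_H(n)$ and $\ve_P(n)$.

Fix $1<p<\infty$. For a weight $w$, let
$$
\sigma=w^{-\frac1{p-1}},\qquad Q=[w]_p=\sup_B\av wB\av\sigma B^{p-1},\qquad L=\log(eQ),\qquad \nu=\max\Big(1,\frac1{p-1}\Big).
$$
The heat characteristic $[w]_p^H$ is the same supremum with heat averages. We abbreviate $\|f\|_w=\|f\|_{L^p(w)}$ and $\|g\|_\sigma=\|g\|_{L^{p'}(\sigma)}$; these norms are dual. The operators we study are
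$$
Rf=\nabla(-\Delta)^{-1/2}f,\qquad Mf(x)=\sup_{r>0}\av{|f|}{B(x,r)}.
$$
Vectors and matrices carry the Euclidean (Hilbert--Schmidt) norm.

On an interval the John--Nirenberg constant equals $1$ \cite{sv}. Slavin and Zatitskii \cite{sz} transferred the sharp estimates on an interval to the heat and Poisson classes on $\rn$. They obtained $\ve_H(n),\ve_P(n)\ge1$, and deduced $\ve_*(n)\ge cn^{-1/2}$ by comparing norms. The same order for cubes is due to Wik \cite{wik}; see also \cite{css}.

For weights there is a similar gap between semigroups and balls. Without a weight, $R$ and $M$ have dimension-free bounds by Stein \cite{stein}. In each fixed dimension their norms on $L^p(w)$ are $O(Q^\nu)$ and $O(Q^{1/(p-1)})$, and these powers are optimal \cite{pet,buck}; the constants depend on $n$. Domelevo, Petermichl and Wittwer \cite{dpw} for $p=2$, and Domelevo, Petermichl and \v Skreb \cite{dps} for all $p$, proved a dimension-free bound for $R$ with the power $\nu$ of the \emph{Poisson} characteristic. That characteristic can be infinite for an $A_p$ weight. Heat characteristics were used for second-order Riesz transforms in \cite{pv}, and dimension-free bounds for $M$ with radial weights are in \cite{dv,cs}.

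We recover the optimal exponents for the classes defined by balls. A comparison of characteristics is too costly for this purpose, because it loses a power of $Q$ (Lemma~\ref{heat}). We show instead that the heat averages which violate the bound given by balls can be discarded. For weights, the reason is that their centers form a set whose lowest Dirichlet eigenvalue is at least of order $n/L$, at unit scale (Lemma~\ref{hardy}). For BMO, truncation and Plancherel's theorem suffice.

Section~\ref{defs} sets up two filtrations, and Section~\ref{main} states the results. The John--Nirenberg constant is treated in Section~\ref{bmo} and the weighted estimates in Section~\ref{proofs}. The letters $c,C$ and the signs $\lesssim,\gtrsim$ involve constants that depend at most on $p$. Dependence on the dimension is always indicated.

\section{Martingale definitions and estimates}\label{defs}

Let $B_r=B(0,r)$, $V_n=|B_1|$ and $\beta_r=\one_{B_r}/|B_r|$. We use two processes $S_t$ with independent increments.

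The \emph{heat process} is Brownian motion, $t>0$. Its density is the Gaussian $\gamma_t$ with covariance $tI$.

For the \emph{ball process}, put $N=n+2$ and fix $\theta\in[1,N]$. Time is $j\in\mathbb Z$, and $S_j=\sum_{i\le j}\xi_i$, where the $\xi_i$ are independent and uniform in $B_{\theta N^i}$. (Scales with ratio about $n$ also underlie the random martingales of \cite{nt}.) The density of $S_j$ is $\phi_{\theta N^j}$, where $\phi_r=\beta_r*\beta_{r/N}*\beta_{r/N^2}*\cdots$. The radii after the first add up to $r/(n+1)$, so
\begin{equation}\label{phi}
\one_{B_{rn/(n+1)}}\le|B_r|\,\phi_r\le\one_{B_{r(n+2)/(n+1)}}.
\end{equation}

In either case, let $Y_t=x+S_t$, where $x$ is distributed according to Lebesgue measure, and let $\E$ denote integration in $x$ and in the path. Each $Y_t$ is again distributed according to Lebesgue measure. Let $\F_t$ be generated by $\{Y_s:s\ge t\}$. Time runs \emph{downward}, and ``first'' and ``later'' refer to this direction.

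Write $f_t$ for the convolution of $f$ with the density of $S_t$. Inside $\E$ it is evaluated at $Y_t$, and then $f_t=\E[f(x)|\F_t]$. Put $q_t=w_t\sigma_t^{p-1}$. Stopping arguments are carried out on a compact interval of times and extended by monotone convergence. As in Rota's theorem \cite{rota}, we return to $\rn$ through $\E[\,\cdot\,|x]$, which is a contraction on $L^p(w)$.

With $m=\frac12(1+\min(p,p'))$, define for $f,g\ge0$
$$
\hat f_t=\sigma_t^{1/m'}\big((f^m\sigma^{1-m})_t\big)^{1/m}\ge f_t,\qquad
\hat g_t=w_t^{1/m'}\big((g^mw^{1-m})_t\big)^{1/m}\ge g_t.
$$
The next lemma repeats arguments of Lerner \cite{ler}, Cruz-Uribe, Martell and P\'erez \cite{cmp}, and Moen \cite{moen}; compare \cite{dps}. We need a form that assumes no global bound on $q_t$.

\begin{lemma}\label{mart}
For $f,g\ge0$ and $A\ge1$,
\begin{align}
\big\|\sup_t\one_{\{q_t<A\}}\hat f_t\big\|_{L^p(w)}&\lesssim A^{\frac1{p-1}}\|f\|_w,\label{doob}\\
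\E\sup_t\one_{\{q_t<A\}}f_tg_t&\lesssim A^\nu\|f\|_w\|g\|_\sigma.\label{sparse}
\end{align}
\end{lemma}

\begin{proof}
Let $F=\sup_t\hat f_t/\sigma_t$ and $G=\sup_t\hat g_t/w_t$. Doob's inequality for the measures weighted by $\sigma$ and $w$ gives $\|F\|_{L^p(\sigma)}\lesssim\|f\|_w$ and $\|G\|_{L^{p'}(w)}\lesssim\|g\|_\sigma$. Where $q_t<A$, we have $\hat f_t^{p-1}\le A\,\E[F^{p-1}|\F_t]/w_t$. The last quotient is the $w$-weighted conditional expectation of $F^{p-1}/w$, so Doob's inequality in $L^{p'}(w)$ proves \eqref{doob}.

For \eqref{sparse} it suffices to consider finitely many times. Let $\tau_0$ be the first time with $q_t<A$ and $f_tg_t>0$. Let $\tau_{k+1}$ be the first time after $\tau_k$ with $q_t<A$ and $f_tg_t>4f_{\tau_k}g_{\tau_k}$. The events $E_k$ that $\tau_k$ occurs and $\tau_{k+1}$ does not are disjoint. Since $\sqrt{f_tg_t}$ is a supermartingale, $E_k$ has conditional probability at least $1/2$ when $\tau_k$ occurs.

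Put $a_k=\E[\sigma\one_{E_k}|\F_{\tau_k}]$ and $b_k=\E[w\one_{E_k}|\F_{\tau_k}]$. By H\"older's inequality, $a_k^{1/p'}b_k^{1/p}\ge1/2$ when $\tau_k$ occurs. For $p\ge2$ this gives
$$
\sigma_{\tau_k}w_{\tau_k}\le Aa_k^{2-p}\big(2a_k^{1/p'}b_k^{1/p}\big)^{p-1}=2^{p-1}A\,a_k^{1/p}b_k^{1/p'}.
$$
For $p<2$, symmetry gives the same bound with the constant $(2A)^{p'-1}$. By H\"older's inequality again, the left side of \eqref{sparse} is at most
$$
4\sum_k\E f_{\tau_k}g_{\tau_k}\lesssim A^\nu\Big(\sum_k\E F^p\sigma\one_{E_k}\Big)^{1/p}\Big(\sum_k\E G^{p'}w\one_{E_k}\Big)^{1/p'}.\qedhere
$$
\end{proof}

\begin{lemma}\label{emb}
Let $\Theta\ge0$ be a supermartingale, continuous in the heat case, with increasing compensator $\mathcal A$. Let $X\ge0$ be a measurable function of $(Y_t,t)$ and let $0\le\vartheta<1$. If $\Theta\le2X^\vartheta$ wherever $X>0$, then
$\E\int X^{1-\vartheta}\,d\mathcal A\lesssim\E\sup_tX$.
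\end{lemma}

\begin{proof}
Stop on first entering $\{2^k<X\le2^{k+1}\}$. At that time $\Theta\le2\cdot2^{(k+1)\vartheta}$, and this bounds the conditional expectation of the later increase of $\mathcal A$. So the contribution of this set is at most $C2^k\,\E\one_{\{\sup X>2^k\}}$. Sum over $k\in\mathbb Z$.
\end{proof}

In the heat case, if $\Theta(y,t)$ is smooth, It\^o's formula gives $d\mathcal A=\mathcal L\Theta\,dt$, where $\mathcal L=\partial_t-\frac12\Delta$.

\section{The main results}\label{main}

\begin{theorem}\label{thw}
For every $1<p<\infty$ there is a constant $C_p$ such that for all $n\ge1$ and $w\in A_p(\rn)$,
\begin{align*}
\|Rf\|_{L^p(w)}&\le C_p\,[w]_p^{\max(1,\frac1{p-1})}\log^{36}(e[w]_p)\,\|f\|_{L^p(w)},\\
\|Mf\|_{L^p(w)}&\le C_p\,[w]_p^{\frac1{p-1}}\log^{12}(e[w]_p)\,\|f\|_{L^p(w)}.
\end{align*}
\end{theorem}

\begin{theorem}\label{thjn}
There is an absolute constant $C$ such that for all $n\ge2$,
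$$
1-Cn^{-1/2}\log^{3/2}n\le\ve_*(n)\le1.
$$
Moreover, $\ve_H(n)=\ve_P(n)=1$ for every $n\ge1$.
\end{theorem}

The proof of Theorem~\ref{thjn} has a by-product for other norms on $\rn$.

\begin{prop}\label{norms}
If the Euclidean balls are replaced by the balls of any norm on $\rn$, then the John--Nirenberg constant lies in $[c,1]$, where $c>0$ is absolute.
\end{prop}

\begin{remark}
The powers of $[w]_p$ in Theorem~\ref{thw} cannot be lowered, even in a fixed dimension \cite{buck,pet}. We have not optimized the logarithmic factors and have not been able to remove them. We also do not know whether $\ve_*(n)=1$ for $n\ge2$. As in \cite{sz}, the factor $C(n,\ve)$ in \eqref{jn} is allowed to depend on $n$.
\end{remark}

\section{The John--Nirenberg constant}\label{bmo}

In this section $f_t=\gamma_t*f$. The lower bound rests on the following lemma, whose constant $2$ corresponds to the exponent $1$.

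\begin{lemma}\label{two}
Let $n$ be large, $\Lambda=2\log n$ and $\delta=n^{-1/2}\log^{3/2}n$. Suppose $\psi\in L^1(\rn)$ and $0\le\psi\le\Lambda$. Let $Z$ be the set of centers of balls $B$ with $\Var_B\psi>1$. Then
$$
\int\psi^2\le(2+C\delta)\int\psi+C(n)|Z|.
$$
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thjn}]
\emph{The upper bounds.} We use widely separated scales, in the spirit of \cite{stz}. Fix a small $\kappa>0$. Take a continuous $\chi:\mathbb R/\mathbb Z\to[0,1]$ with mean $1-\kappa$ that equals $1$ on a set of measure at least $1-\kappa-\kappa^2$. For integers $d,\omega\ge1$, put
$$
\Phi(s_1,\dots,s_d)=\kappa\sum_{k=1}^d\prod_{j\le k}\chi(s_j),\qquad
\varphi_\omega(x)=\Phi(\omega x_1,\omega^2x_1,\dots,\omega^dx_1).
$$
Under a ball, heat or Poisson average, $x_1$ has the law of $y+r\xi$, where $\xi$ has a fixed density.

Take any $y_\omega,r_\omega$, and let $\omega\to\infty$ along a subsequence on which each $\omega^jy_\omega$ converges modulo $1$ and each $\omega^jr_\omega$ converges in $[0,\infty]$. Let $i$ be the first index for which the latter limit is positive; if there is none, the variance tends to $0$. By the Riemann--Lebesgue lemma, in the limit law the $s_j$ with $j<i$ are constant, while those with $j>i$ are uniform and independent of each other and of $s_i$. Up to an additive constant and a factor in $[0,1]$, $\Phi$ then equals $X=\kappa\sum_{k\ge i}\Pi_k$, where $\Pi_k=\prod_{j=i}^k\chi(s_j)$. For $l\ge k$,
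$$
E\,\Pi_k\Pi_l\le E\,\Pi_l=(1-\kappa)^{l-k}E\,\Pi_k.
$$
Hence $EX^2\le2EX$ and $\Var X\le1$. So, in each of the three norms, $\limsup_\omega\|\varphi_\omega\|\le1$.

Under one fixed average, the law of $\varphi_\omega$ tends to that of $\Phi$ on the torus. The latter has mean at most $1$ and gives mass at least $(1-\kappa-\kappa^2)^d$ to the value $d\kappa$. An admissible exponent $\ve$ therefore satisfies $(1-\kappa-\kappa^2)^d\le C(n,\ve)e^{-\ve(d\kappa-2)}$ for large $d$. Letting $d\to\infty$ and then $\kappa\to0$ gives $\ve\le1$. Since $\ve_H(n),\ve_P(n)\ge1$ by \cite{sz}, both equal $1$.

\emph{The lower bound.} We may assume that $n$ is large. Let $\|\varphi\|_*\le1$, $\av\varphi{B_1}=0$ and $E_\lambda=\{\varphi>\lambda\}\cap B_2$. By \eqref{jn}, there is $\ve_1>\ve_*(n)$ such that $|E_\lambda|^{1+1/n}\le C(n)e^{-\ve_1\lambda}$. Truncating $\varphi$ from above preserves this inequality and the norm bound. So we may assume that $\varphi$ is bounded above, provided our estimates are uniform.

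For $1\le\rho\le2$ and $\lambda\ge0$, put $\psi=\one_{B_\rho}\min((\varphi-\lambda)_+,\Lambda)$. A ball on which $\psi$ has variance greater than $1$ must meet $\partial B_\rho$, and $\{\psi>0\}$ must fill at least a fraction $\Lambda^{-2}$ of it. Its diameter is therefore at most $\ell=C(n)|E_\lambda|^{1/n}$. The weak type inequality for $M$ gives $|Z|\le C(n)|E_\lambda\cap\{\rho-\ell\le|x|\le\rho\}|$, whence
\begin{equation}\label{collar}
\int_1^2|Z|\,d\rho\le C(n)\,\ell\,|E_\lambda|\le C(n)e^{-\ve_1\lambda}.
\end{equation}
Put $D(\lambda)=\int_1^2|E_\lambda\cap B_\rho|\,d\rho$. Integrating Lemma~\ref{two} in $\rho$, we get, with $a=1+C\delta/2$,
$$
\int_0^\Lambda(u-a)D(\lambda+u)\,du\le C(n)e^{-\ve_1\lambda}.
$$
Multiply by $e^{\ve\lambda}$, where $0<\ve<\ve_1$, and integrate over $\lambda>0$. Since $D\le|B_2|$, this yields
$$
k(\ve)\int_0^\infty e^{\ve\lambda}D(\lambda)\,d\lambda\le C(n,\ve),\qquad k(\ve)=\int_0^\Lambda(u-a)e^{-\ve u}\,du.
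$$
If $k(\ve_*(n))$ were positive, then $k(\ve)>0$ for some $\ve\in(\ve_*(n),\ve_1)$, and \eqref{jn} would hold with this $\ve$. Thus $k(\ve_*(n))\le0$, which says that
$$
\frac1\ve-\frac\Lambda{e^{\ve\Lambda}-1}\le a\quad\text{at }\ve=\ve_*(n).
$$
The left side is the mean of an exponential law restricted to $[0,\Lambda]$, so it decreases in $\ve$. It exceeds $a$ at $\ve=1-C'\delta$ for a suitable absolute $C'$. Hence $\ve_*(n)\ge1-C'\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{two}]
Let $j(|\xi|)$ be the Fourier transform of $\beta_{\sqrt{n+1}}$. Bessel's equation reads $j'+sj=-sj''/(n+1)$. Also $|j''|\le1$, since a coordinate has variance at most $1$. Integrating $(e^{s^2/2}j)'$ gives
$$
|j(s)-e^{-s^2/2}|\le(1-e^{-s^2/2})/(n+1).
$$
Moreover $|j(s)|\lesssim1/s$, because the density of a coordinate is unimodal and bounded by an absolute constant. By Plancherel's theorem,
\begin{equation}\label{planch}
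\int_0^\infty\big\|\beta_{\sqrt{(n+1)t}}*f-f_t\big\|_2^2\,\frac{dt}t\lesssim\frac{\log n}{n^2}\,\|f\|_2^2.
\end{equation}

Put $u=\psi_t$, $v=(\psi^2)_t$ and $g=v-(2+\delta)u$. Take a smooth $\eta:\mathbb R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[1+\sqrt\delta/2,\infty)$, with $|\eta'|+|\eta''|\lesssim1/\delta$. Let $\zeta$ be smooth and convex, zero on $(-\infty,0]$, with $\zeta'\le1$. The function $I(t)=\int\eta(u)\zeta(g)\,dy$ tends to $0$ as $t\to0$, since $\psi^2\le2\psi$ where $\psi\le2$. Also
$$
I'(t)=-\frac12\int\big(\eta''\zeta|\nabla u|^2+2\eta'\zeta'\,\nabla u\cdot\nabla g+\eta\zeta''|\nabla g|^2\big)\,dy.
$$
The last term is non-negative. The first two are supported in
$E=\{1\le u\le1+\sqrt\delta/2,\ g>0\}$, where $\zeta(g)\le v\le2\Lambda$. For large $t$ we have $\eta(u)\equiv1$. Letting $\zeta(g)$ increase to $g_+$, we obtain
\begin{equation}\label{defect}
\int\psi^2-(2+\delta)\int\psi\lesssim\frac1\delta\iint_E\big(\Lambda|\nabla u|^2+\Lambda^{-1}|\nabla g|^2\big)\,dy\,dt.
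\end{equation}

Since $t|\nabla f_t|^2\le(f^2)_t$, the integrand is $O(\Lambda^2/t)$ on $E$. On $E$ we also have
$$
v-u^2>1+\delta u-(u-1)^2\ge1+3\delta/4.
$$
So if $(y,t)\in E$ and $y\notin Z$, then $u$ or $v$ differs by at least $c\delta$ from the corresponding average over $B(y,\sqrt{(n+1)t})$. By \eqref{planch}, these points contribute to \eqref{defect} at most
$$
C\,\frac{\Lambda^2}{\delta^3}\,\frac{\log n}{n^2}\int(\psi^2+\psi^4)\lesssim\frac{\Lambda^6}{\delta^3n^2}\int\psi\lesssim\delta\int\psi.
$$
For the points with $y\in Z$, use Cauchy--Schwarz and the $L^4$ boundedness of the Littlewood--Paley function $(\int_0^\infty|\nabla f_t|^2dt)^{1/2}$. They contribute at most $C(n)(|Z|\int\psi)^{1/2}\le\delta\int\psi+C(n)|Z|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{norms}]
The upper bound and \eqref{collar} did not use the Euclidean structure. Take $\Lambda=4$, and put $E=E_{\lambda+4}\cap B_\rho$ and $G=(E_\lambda\setminus E_{\lambda+4})\cap B_\rho$. Almost every $x\in E$ is the center of a ball in which $E$ has density $1/3$. If $M\one_G(x)\le1/3$, then $\psi$ equals $4$ on a third of that ball and $0$ on another third, so $x\in Z$.

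By Bourgain's theorem \cite{bour}, the centered maximal operator of any norm is bounded on $L^2$ with an absolute constant. Hence $|E|\le C|G|+|Z|$, and
$$
(1+C)D(\lambda+4)-CD(\lambda)\le C(n)e^{-\ve_1\lambda}.
$$
The argument above now applies with $k(\ve)=(1+C)e^{-4\ve}-C$ and gives the lower bound $\frac14\log(1+1/C)$.
\end{proof}

\section{Proof of the weighted estimates}\label{proofs}

Theorem~\ref{thw} follows by applying the first proposition below when $n<C_0L^4$ and the second otherwise.

\begin{prop}\label{low}
For all $n$, $\|Rf\|_w\lesssim n^9Q^\nu\|f\|_w$ and $\|Mf\|_w\lesssim n^3Q^{1/(p-1)}\|f\|_w$.
\end{prop}

\begin{prop}\label{high}
There is $C_0=C_0(p)$ such that for $n\ge C_0L^4$,
$$
\|Rf\|_w\lesssim\sqrt L\,Q^\nu\|f\|_w,\qquad\|Mf\|_w\lesssim L\,Q^{\frac1{p-1}}\|f\|_w.
$$
\end{prop}

In both proofs we may take $f\ge0$. We may also assume that $f$ and the dual test functions are bounded, non-zero and compactly supported.

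\subsection{Polynomial dependence on the dimension}

\begin{proof}[Proof of Proposition~\ref{low}]
We use the ball process, for which $q_j\le e^pQ$ by \eqref{phi}.

Two unit balls with centers at most $\sqrt2$ apart contain a common double cone of base radius $2^{-1/2}$ and half-height $1-2^{-1/2}$. Since $V_{n-1}\ge V_n/2$, it follows that $\beta_{\sqrt2r}\lesssim n\,\beta_r*\beta_r$. By \eqref{phi}, $\beta_r\le e^2\phi_\rho$ whenever $1+\frac1n\le\rho/r\le(1+\frac1n)^2$. Such a $\rho$ can be found in the form $\theta N^j$, with $\theta$ in a fixed set of $O(n\log N)$ values. Thus
$$
Mf(x)\lesssim n\sum_\theta\E[\sup_jf_j\,|\,x],
$$
and \eqref{doob} gives the bound for $M$.

Let $\psi$ be the probability density proportional to $(1-|x|^2)_+^3$. Then $|\nabla\psi|\lesssim n^3\beta_1$ and $|\Delta\psi|\lesssim n^4\beta_1$. Put $k_r=r^{-n}\psi(\cdot/r)*\phi_{r/N}$. These are the dilates of a radial probability density supported in $B_2$; let $b(|\xi|)$ be its Fourier transform. Then
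$$
-\int_0^\infty\langle r\partial_ik_r*f,\ r^2\Delta k_r*g\rangle\,\frac{dr}r=\langle R_if,g\rangle\int_0^\infty s^2b(s)^2\,ds,
$$
and the last integral is finite and bounded below by an absolute constant. Write $\E_j=\E[\,\cdot\,|\F_j]$. Given $\F_j$, the point $Y_{j-1}$ is uniform in $B(Y_j,\theta N^j)$. Since $\nabla\psi$ and $\Delta\psi$ have mean zero,
\begin{equation}\label{treil}
|\langle R_if,g\rangle|\lesssim n^7\int_1^N\sum_j\E\big[\E_j|f_{j-1}-f_j|\cdot\E_j|g_{j-1}-g_j|\big]\,\frac{d\theta}\theta.
\end{equation}
Sums of this type appear in \cite{treil}.

We may take $g\ge0$. If $X,X'\ge0$ have mean $1$, then $1-E\sqrt X=\frac12E(\sqrt X-1)^2\ge\frac18(E|X-1|)^2$, and so
$$
1-E(XX')^{1/4}\ge\tfrac18\,E|X-1|\,E|X'-1|.
$$
With $\Theta_j=(f_jg_j)^{1/4}$, the product in \eqref{treil} is therefore at most $8(f_jg_j)^{3/4}(\Theta_j-\E_j\Theta_{j-1})$. By Lemma~\ref{emb} and \eqref{sparse}, the sum is $O(Q^\nu\|f\|_w\|g\|_\sigma)$. Integration in $\theta$ and summation in $i$ cost a factor $n\log N$.
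\end{proof}

\subsection{Heat averages of an $A_p$ weight}

From now on we use the heat process and assume $n\ge C_0L^4$. The constant $C_0$ is taken large enough for each step, and no other constant depends on it.

For $f\ge0$ and a fixed $(y,t)$, let $\mathsf P^f$ and $\mathsf E^f$ refer to a random vector $\xi$ with density $f(y+\sqrt t\xi)\gamma_1(\xi)/f_t(y)$. Then
\begin{equation}\label{tilt}
\mathsf E^f\xi=\sqrt t\,\nabla\log f_t(y),\qquad
\mathsf E^fe^{k\cdot\xi}=e^{|k|^2/2}\,\frac{f_t(y+\sqrt tk)}{f_t(y)}.
\end{equation}

\begin{lemma}\label{heat}
We have $[w]_p^H\le e^{CL}$. For $\mathsf E=\mathsf E^w$ or $\mathsf E^\sigma$, all $k\in\rn$ and all unit vectors $\theta$,
\begin{equation}\label{subg}
\mathsf Ee^{k\cdot\xi}\le e^{CL+|k|^2},\qquad
\mathsf Ee^{(\theta\cdot\xi)^2/8}\le e^{CL},\qquad
\mathsf E(\theta\cdot\xi)^2\lesssim L.
\end{equation}
In particular, $|\nabla\log w_t|^2+|\nabla\log\sigma_t|^2\lesssim L/t$. If $\xi,\xi'$ are independent with laws $\mathsf P^w,\mathsf P^\sigma$, then $\sqrt n/4\le|\xi-\xi'|\le6\sqrt n$ with probability at least $1/2$.
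\end{lemma}

\begin{proof}
By translation and dilation, it suffices to bound $q_t(0)$ for $t=1/(n+2)$. Put $v(r)=\exp\av{\log w}{B_r}$. The radial weight $v(|x|)$ is a geometric mean of rotations and dilations of $w$, so its characteristic is at most $Q$ by H\"older's inequality. By Jensen's inequality, $\av w{B_r}\le Qv(r)$ and $\av\sigma{B_r}^{p-1}\le Q/v(r)$.

The Gaussian $\gamma_t$ is a mixture of the $\beta_r$, in which $r$ has density proportional to $r^{n+1}e^{-(n+2)r^2/2}$. Thus
\begin{equation}\label{rad}
q_t(0)\le Q^2\,Ev(r)\,\big(Ev(r)^{1-p'}\big)^{p-1},
\end{equation}
where $u=\log r$ has density at most $C\sqrt n\,e^{-cn\min(u^2,|u|)}$.

Now let $x$ be uniform in a unit ball whose boundary contains $0$. A spherical cap has at least the area of its base, and $V_{n-1}/V_n\gtrsim\sqrt n$. So the density of $\log|x|$ at $|x|=\rho<2$ is at least $c\sqrt n\,(1-(1-\rho^2/2)^2)^{n/2}$. With $\delta=\sqrt{L/n}$, this exceeds $\sqrt n\,e^{-CL}$ for $|\log(\rho/\sqrt2)|\le\delta$. Put
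$$
a_k=\sqrt n\int_{k\delta}^{(k+1)\delta}v(e^u)\,du,\qquad
b_k=\sqrt n\int_{k\delta}^{(k+1)\delta}v(e^u)^{1-p'}du.
$$
Testing $v$ on dilates of our ball gives $a_kb_l^{p-1}\le e^{CL}$ for $|k-l|\le1$, while H\"older's inequality gives $a_kb_k^{p-1}\ge1$. Hence $a_k\le e^{CL|k|}a_0$ and $b_k\le e^{CL|k|}b_0$. Since $n\delta^2=L$ and $n\delta\ge\sqrt{C_0}\,L$, the two expectations in \eqref{rad} are at most $e^{CL}a_0$ and $e^{CL}b_0$. This proves the first claim.

By Jensen's and H\"older's inequalities,
$$
1\le\Big(\int e^{k\cdot\xi/p}\gamma_1(\xi)\,d\xi\Big)^p\le q_t(y)\,\mathsf E^we^{k\cdot\xi}.
$$
By \eqref{tilt} this says $w_t(y)\le e^{CL+|k|^2/2}w_t(y+\sqrt tk)$. Exchanging the two points gives the first bound in \eqref{subg}; the case of $\sigma$ is symmetric. Integrating it over a Gaussian $k\in\mathbb R\theta$ of variance $1/4$ gives the second bound, and Jensen's inequality gives the third. Integration over a Gaussian $k\in\rn$ gives $\mathsf Ee^{|\xi|^2/8}\le2^{n/2}e^{CL}$. So $|\xi|^2$ and $|\xi'|^2$ exceed $8n$ with probability at most $e^{CL-n/2}$.

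For the lower bound take $y=0$ and $t=1$. Let $I=\{|x|^2\le n/4\}$ and $O=\{|x|^2\ge n/3\}$. Since $\int_O\gamma_{1/2}\ge1/2$, H\"older's inequality gives
$$
\int_Iw\gamma_{1/2}\le w_{1/2}(0)\le2^p[w]_p^H\int_Ow\gamma_{1/2}.
$$
The ratio $\gamma_1/\gamma_{1/2}$ is proportional to $e^{|x|^2/2}$, so $\mathsf P^w(I)\le e^{CL-n/24}$. By \eqref{subg} and independence, $\xi'\cdot\xi/|\xi|>\sqrt n/4$ with probability $O(L/n)$. Outside these two events, $|\xi-\xi'|\ge\sqrt n/4$.
\end{proof}

\subsection{The exceptional set}

The next lemma is the step that produces the optimal powers of $Q$. For two points $x,x'$, the Gaussians centered near their bisecting hyperplane are controlled by balls containing both points. Any other center can be moved to that hyperplane along a single direction, and this direction is nearly isotropic.

\begin{lemma}\label{hardy}
There is $A_0=A_0(p)\ge1$ such that every locally Lipschitz $h\in W^{1,2}(\rn)$ vanishing on $\{y:q_t(y)\le A_0Q\}$ satisfies
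$$
\int h^2\lesssim\frac{Lt}n\int|\nabla h|^2.
$$
\end{lemma}

\begin{proof}
We may take $t=1$; write $\gamma=\gamma_1$. For a function $\psi$ of one variable and $|\zeta_0|\le1$, Cauchy--Schwarz and Fubini give $\int|\psi-\psi(\zeta_0)|^2e^{-\zeta^2}\lesssim\int|\psi'|^2e^{-\zeta^2}$. Averaging over $|\zeta_0|\le1/D$, we get for $D\ge1$
\begin{equation}\label{trace}
\int\psi^2e^{-\zeta^2}d\zeta\lesssim D\int\psi^2e^{-\zeta^2-D|\zeta|}\,d\zeta+\int|\psi'|^2e^{-\zeta^2}d\zeta.
\end{equation}

Now put $\psi=h/\sqrt{w_1\sigma_1}$. For $x\ne x'$ let
$$
D=|x-x'|,\quad\omega=\frac{x-x'}D,\quad\zeta=\Big(y-\frac{x+x'}2\Big)\cdot\omega,\quad k(y)=\gamma(x-y)\gamma(x'-y).
$$
On each line parallel to $\omega$, $k$ is a multiple of $e^{-\zeta^2}$. Also $ke^{-D|\zeta|}=\mu^2$, where $\mu=\min(\gamma(x-y),\gamma(x'-y))$. So for $\sqrt n/4\le D\le6\sqrt n$, \eqref{trace} gives
\begin{equation}\label{pair}
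\int\psi^2k\,dy\lesssim\sqrt n\int\psi^2\mu^2\,dy+\frac1n\int\big(\nabla\psi\cdot(x-x')\big)^2k\,dy.
\end{equation}
Integrate over these pairs against $w(x)\sigma(x')\,dx\,dx'$. By Lemma~\ref{heat}, the left side becomes at least $\frac12\int h^2$, and the last term becomes at most
$$
\frac{CL}n\int w_1\sigma_1|\nabla\psi|^2\lesssim\frac Ln\int|\nabla h|^2+\frac{L^2}n\int h^2.
$$

For the middle term, fix $y$ with $h(y)\ne0$. Let $B^\lambda$ be the ball $\{x:\gamma(x-y)>\lambda\}$, and put $a=\av w{B^\lambda}/w_1(y)$ and $b=\av\sigma{B^\lambda}/\sigma_1(y)$. Both have mean $1$ for the probability measure $|B^\lambda|\,d\lambda$. Since $ab^{p-1}\le Q/q_1(y)\le1/A_0$, we have $\min(a,b)\le A_0^{-1/p}$, and hence $ab\le A_0^{-1/p}(a+b)$. By Stirling's formula,
$$
\lambda|B^\lambda|\le\max_rV_nr^n(2\pi)^{-n/2}e^{-r^2/2}\lesssim n^{-1/2}.
$$
Consequently
$$
\sqrt n\iint w(x)\sigma(x')\mu^2\,dx\,dx'=2\sqrt n\,w_1\sigma_1\int\lambda|B^\lambda|^2ab\,d\lambda\lesssim A_0^{-1/p}w_1\sigma_1.
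$$
We have shown that
$$
\int h^2\lesssim\Big(A_0^{-1/p}+\frac{L^2}n\Big)\int h^2+\frac Ln\int|\nabla h|^2.
$$
The first term on the right is absorbed when $A_0$ and $C_0$ are large.
\end{proof}

Let $\mathcal B=\{(y,t):q_t(y)\ge eA_0Q\}$. For $f\ge0$ and a vector field $\g$ with $g=|\g|$, put
$$
\alpha=\nabla\log f_t,\qquad\beta=\nabla\log g_t,\qquad\Gamma=|\alpha|^2+|\beta|^2+|\nabla\g_t|^2/g_t^2.
$$
Double integrals below are with respect to $dy\,dt$.

\begin{lemma}\label{bil}
There are $c_1,C_1>0$ such that whenever $\|f\|_w=\|g\|_\sigma=1$,
\begin{equation}\label{crude}
\iint f_tg_t\big(\Gamma e^{c_1t\Gamma}+|\nabla\log q_t|^2\big)\le e^{C_1L}.
\end{equation}
If $f$ and $g$ are also bounded and compactly supported, then
\begin{gather}
\iint_{\mathcal B}\frac{f_tg_t}t\le\frac{e^{-C_1L}}n,\label{bad}\\
\iint f_tg_t\,\Gamma\lesssim Q^\nu,\qquad\iint f_tg_t\,t\Gamma^2\lesssim LQ^\nu.\label{sharp}
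\end{gather}
\end{lemma}

\begin{proof}
Let $\mathbf v=\g_t/g_t$, $V=g_t\sqrt{2-|\mathbf v|^2}$ and $\Theta=(f_tV)^{1/4}$. The Hessian of $\sqrt{2-|\mathbf v|^2}$ in $\mathbf v$ is at most $-I/\sqrt2$, so $\mathcal LV\ge\frac14V|\nabla\mathbf v|^2$. With $\beta'=\nabla\log V$,
$$
\frac{\mathcal L\Theta}\Theta=\frac{\mathcal LV}{4V}+\frac{|\alpha|^2+|\beta'|^2}8-\frac{|\alpha+\beta'|^2}{32}\ge\frac{|\nabla\mathbf v|^2+|\alpha|^2+|\beta'|^2}{16}\gtrsim\Gamma.
$$
The last step uses $|\beta-\beta'|\le|\nabla\mathbf v|$ and $|\nabla\g_t|/g_t\le|\nabla\mathbf v|+|\beta|$. Lemma~\ref{emb} with $\vartheta=1/4$ and $X=\one_{\mathcal B^c}f_tg_t$, followed by \eqref{sparse}, gives
\begin{equation}\label{good}
\iint_{\mathcal B^c}f_tg_t\,\Gamma\lesssim Q^\nu.
\end{equation}

Let $\kappa_f=\max_{|\theta|=1}\mathsf E^f(\theta\cdot\xi)^2$, attained at $\theta$. For small $c$, Jensen's and H\"older's inequalities and \eqref{subg} give
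$$
f_te^{c\kappa_f}\le f_t\,\mathsf E^fe^{c(\theta\cdot\xi)^2}\le\hat f_t\big(\mathsf E^\sigma e^{cm'(\theta\cdot\xi)^2}\big)^{1/m'}\le e^{CL}\hat f_t,
$$
and similarly for $g$. We have $\sqrt t\,\nabla\g_t/g_t=\mathsf E^g[\xi\otimes\g/g]$, with $\g/g$ evaluated at $y+\sqrt t\xi$. Cauchy--Schwarz in each component of $\g/g$ then shows that $t\Gamma\le\kappa_f+2\kappa_g$. Thus, for small $c_1$,
$$
X:=f_tg_te^{2c_1t\Gamma}\le e^{CL}\hat f_t\hat g_t.
$$
By \eqref{doob}, its analog for $(p',\sigma)$, and Lemma~\ref{heat}, $\E\sup X\le e^{CL}$. Lemma~\ref{emb} with $\vartheta=1/4$ now bounds the first term in \eqref{crude}. For the second, note that $0\le\log q_t\le CL$ and
$$
\mathcal L\log q_t=\tfrac12|\nabla\log w_t|^2+\tfrac{p-1}2|\nabla\log\sigma_t|^2\gtrsim|\nabla\log q_t|^2,
$$
and apply Lemma~\ref{emb} with $\vartheta=0$ to $(\log q_t)/(CL)$.

To prove \eqref{bad}, we insert an exponential cutoff into Lemma~\ref{hardy}, as in Agmon's decay estimates. Put
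$$
J=C_1L+\log n+1,\qquad\chi=\Big(\min\Big(\frac{q_t}{A_0Q},\,e\Big)^J-1\Big)_+,\qquad h=\chi\sqrt{f_tg_t}.
$$
We have $|\nabla\chi|\le J(\chi+1)|\nabla\log q_t|$ and $t|\nabla\log q_t|^2\lesssim L$. Since $\chi\le e^J$, also $\chi^2t\Gamma\le(2J/c_1)\chi^2+t\Gamma e^{c_1t\Gamma}$. Lemma~\ref{hardy} therefore gives
$$
\int\chi^2f_tg_t\,dy\le\frac{CL^2J^2}n\int f_tg_t\big(\chi^2+t\Gamma e^{c_1t\Gamma}+t|\nabla\log q_t|^2\big)\,dy.
$$
For $C_0$ large the coefficient is at most $1/2$. Absorb the term with $\chi^2$, integrate against $dt/t$, and use \eqref{crude}. On $\mathcal B$ we have $\chi=e^J-1\ge ne^{C_1L}$, so \eqref{bad} follows.

By Cauchy--Schwarz, \eqref{crude} and \eqref{bad},
$$
\iint_{\mathcal B}f_tg_t\,\Gamma\le\Big(\iint_{\mathcal B}\frac{f_tg_t}t\Big)^{1/2}\Big(\iint f_tg_t\,t\Gamma^2\Big)^{1/2}\lesssim1.
$$
With \eqref{good}, this is the first bound in \eqref{sharp}. The second follows from the first and \eqref{crude}, because $c_1t\Gamma\le C_1L+e^{c_1t\Gamma-C_1L}$.
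\end{proof}

\subsection{The Riesz vector}

\begin{proof}[Proof of Proposition~\ref{high} for $R$]
Normalize $\|f\|_w=\|g\|_\sigma=1$. By Plancherel's theorem,
$$
\frac{\sqrt\pi}2\,\langle Rf,\g\rangle=\iint\sqrt t\;\nabla^2f_t\cdot\nabla\g_t.
$$
Since $\nabla^2f_t=f_t(\nabla\alpha+\alpha\otimes\alpha)$, Cauchy--Schwarz and \eqref{sharp} reduce the claim to
\begin{equation}\label{cacc}
\iint f_tg_t\,t|\nabla\alpha|^2\lesssim LQ^\nu.
$$
Put $I(t)=t\int f_tg_t|\alpha|^2dy$. The identity $\mathcal L(f_t|\alpha|^2)=-f_t|\nabla\alpha|^2$ gives
$$
I'(t)=\int f_tg_t\big(|\alpha|^2-t|\nabla\alpha|^2-t|\alpha|^2\alpha\cdot\beta-2t\,(\nabla\alpha)\alpha\cdot\beta\big)\,dy.
$$
Integration by parts is justified because $f_tg_t$ has Gaussian decay and the logarithmic derivatives grow polynomially. Hence
$$
\frac12\int f_tg_t\,t|\nabla\alpha|^2dy\le-I'(t)+\int f_tg_t(\Gamma+3t\Gamma^2)\,dy.
$$
By \eqref{sharp}, $\int I(t)\,dt/t<\infty$, so $I\to0$ along some sequences tending to $0$ and to $\infty$. Integrating between them proves \eqref{cacc}.
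\end{proof}

\subsection{The maximal operator}

\begin{proof}[Proof of Proposition~\ref{high} for $M$]
\emph{Step 1: the heat maximal function.} Let $H^*f=\sup_tf_t$. We have $f_{2t}\le\sqrt e\,f_{2s}$ for $t\le s\le t(1+1/n)$, and $f_{2s}(x)=\E[f_s|x]$. Averaging in $s$ gives
$$
H^*f(x)\lesssim\E\big[\sup_s\one_{\mathcal B^c}f_s\,\big|\,x\big]+n\int_0^\infty\gamma_s*\big(\one_{\mathcal B}(\cdot,s)f_s\big)(x)\,\frac{ds}s.
$$
Use \eqref{doob} for the first term, and \eqref{bad} with duality for the second. The result, which extends to all $f\ge0$ by monotone convergence, is
\begin{equation}\label{hmax}
\|H^*f\|_w\lesssim Q^{\frac1{p-1}}\|f\|_w.
\end{equation}

\emph{Step 2: a pointwise bound for $M$.} Let $\Phi(u)=\cosh u-1$, and let $\epsilon=\epsilon(p)>0$ be small. For $2^j\le s<2^{j+1}$ put $T=n2^j/32$ and $k_s=\epsilon\sqrt{s/T}\,\nabla\log f_s$. Define
$$
W^s(x)=\int\gamma_T(x-y)\,\Phi\big(k_s(y)\cdot(x-y)\big)f_s(y)\,dy,\qquad W=\int_0^\infty W^s\,\frac{ds}s.
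$$
We claim that for every $\Lambda\ge1$,
\begin{equation}\label{point}
Mf\lesssim\Lambda H^*f+e^{-\Lambda}H^*W.
\end{equation}

It suffices to bound the mean of $f(x+z)$ over a shell $r/2\le|z|\le r$. Choose $j$ with $2^j\le r^2/n^2<2^{j+1}$, and let $2^j\le s<2^{j+1}$. Let $G$ be a standard Gaussian vector and let $z$ lie in the shell. With probability at least $1/4$ we have $z\cdot G\le0$ and $|G|^2\le2n$, and then
$$
r/4\le|z+\sqrt sG|\le r\sqrt{1+4/n}.
$$
This larger shell has comparable volume. So the mean of $f$ over the first shell is at most $C$ times the mean of $\bar f=\int_{2^j}^{2^{j+1}}f_s\,ds/s$ over the second. The latter is at most the mean of $\bar f$ over a sphere $|z|=\rho$, for some $\rho\in[r/4,2r]$.

Put $t=\rho^2/n$, so that $2T\le t\le256T$. Under $\gamma_t$, the density of $|z|$ is at least $c/\sqrt t$ on $[\rho,\rho+\sqrt t]$. By the fundamental theorem of calculus along rays, our spherical mean is at most
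$$
C\int\gamma_t(z)\Big(\bar f(x+z)+n^{-1/2}|\nabla\bar f(x+z)\cdot z|\Big)dz.
$$
Now $n^{-1/2}|\nabla f_s\cdot z|\le\epsilon^{-1}f_s|k_s\cdot z|$, and $|u|\lesssim\Lambda+e^{-\Lambda}\Phi(u/256)$. For each fixed $k$, Jensen's inequality for a Brownian bridge gives
$$
\gamma_t(z)\,\Phi\Big(\frac{k\cdot z}{256}\Big)\le\gamma_t(z)\,\Phi\Big(\frac Tt\,k\cdot z\Big)\le\int\gamma_{t-T}(z-z')\gamma_T(z')\Phi(k\cdot z')\,dz'.
$$
Since $t$ and $T$ do not depend on $s\in[2^j,2^{j+1})$, the mean is at most $C\Lambda H^*f(x)+Ce^{-\Lambda}\gamma_{t-T}*W(x)$. This proves \eqref{point}.

\emph{Step 3: the error term.} Let $g\ge0$. By \eqref{tilt}, H\"older's inequality and \eqref{subg},
$$
g_t(y+\sqrt tk)\le e^{CL+m'|k|^2}\hat g_t(y).
$$
Convolving with $\gamma_t$, we find that
$$
g^\sharp(x):=\sup_{t,k}e^{-2m'|k|^2}g_t(x+\sqrt tk)\le e^{CL}\,\E[\sup_t\hat g_t\,|\,x].
$$
Thus $\|g^\sharp\|_\sigma\le e^{CL}\|g\|_\sigma$, by Lemma~\ref{heat} and \eqref{doob} for $(p',\sigma)$. Since $T\ge2s$ and $g_T=\gamma_s*g_{T-s}$, we also have $g_T(y+\sqrt Tk)\le e^{4m'|k|^2}(g^\sharp)_s(y)$.

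Put $\lambda=\sqrt T|k_s(y)|=\epsilon\sqrt s\,|\nabla\log f_s(y)|$. The inequality $\Phi(\lambda u)\le\lambda^2\cosh((1+\lambda)u)$ and \eqref{tilt} now give
$$
\int W^sg\lesssim\int f_s\,(g^\sharp)_s\,\lambda^2e^{C\lambda^2}\,dy,
$$
with $C$ independent of $\epsilon$. Choose $\epsilon$ so that $C\epsilon^2\le c_1$. Integrating against $ds/s$ and applying \eqref{crude} with $\g=(g^\sharp,0,\dots,0)$, we obtain $\|W\|_w\le e^{C_2L}\|f\|_w$ for some $C_2\ge1$. Take $\Lambda=C_2L$ in \eqref{point} and apply \eqref{hmax} to $f$ and to $W$. This completes the proof of Proposition~\ref{high}, and of Theorem~\ref{thw}.
\end{proof}

\end{document}
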